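\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\ep{\varepsilon}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\newcommand{\MM}{{\mathcal{M}}}
\newcommand{\MO}{{\mathcal{O}}}
\newcommand{\MP}{{\mathcal{P}}}
\newcommand{\MV}{{\mathcal{V}}}
\DeclareMathOperator{\ddim}{ddim}
\DeclareMathOperator{\adim}{adim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\newtheorem{defn}{{\sc Definition}}[section]
\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{lem}[thm]{{\sc Lemma}}
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{rem}{\sc Remark}[section]
\newtheorem{eg}{\sc Example}[section]
\def\proof{{\noindent\em Proof.} }
\def\qed{\hfill $\Box$ \par\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Symbolic Representations over Alphabets\\ of Least Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
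\noindent This paper determines how small the alphabet of a conjugate symbolic representation can be. Let an injective continuous self-map of a compact metric space have dynamical dimension $d$ in the sense of Meyerovitch. It is shown that if $d<n$, the map is conjugate to a one-sided subshift over a fixed $n$-dimensional alphabet, a product of $n$ dendrites. No alphabet of dimension less than $d$ is possible. The least dimension of an alphabet is therefore $\lceil d\rceil$ when $d$ is not an integer; when $d$ is an integer it is $d$ or $d+1$, and both cases occur. The best previous general bound was $\lfloor 2d\rfloor+1$, for two-sided shifts over cubes. The result, and also the sharp bound for cubes, are then proved for all actions of all groups of locally subexponential growth, free or not. Along the way it is shown that all these actions have dynamical comparison.

\vspace{0.3cm}
\noindent {\bf Key words:} \ Continuous Map, Representation, Subshift, Dynamical Dimension, Dendrite, Comparison
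\end{abstract}

\section{Introduction}

One of the oldest ways to study an iterated map is to describe each orbit by a sequence of symbols. The map then becomes the shift, and its particular features pass into the set of admissible sequences. With finitely many symbols the description can be a conjugacy only when the phase space is totally disconnected, so a general theory has to allow a continuum of symbols.

Fu, Lu, Ashwin and Duan \cite{Fu} studied such representations systematically. Their basic theorem \cite[Theorem 3.1]{Fu} says that a continuous self-map of a metric space $X$ is conjugate to a one-sided subshift over the alphabet $X$. In this model a single symbol already holds the whole state. It is natural to ask how much smaller the alphabet can be made, size being measured by covering dimension.

For homeomorphisms of compact spaces, two-sided shifts and the alphabets $[0,1]^m$, the question has a long history. Lindenstrauss and Weiss \cite{LW} showed that mean dimension is an obstruction, and Lindenstrauss \cite{Lin} represented the minimal systems of mean dimension less than $m/36$. Gutman and Tsukamoto \cite{GT} reached $m/2$, which is optimal by \cite{LT}. Dranishnikov and Levin \cite{DL} found that for general systems mean dimension and periodic points are not the only obstructions. Meyerovitch \cite{Mey} then introduced the dynamical dimension, which equals mean dimension for infinite minimal systems. The best general result is due to Shi \cite{Shi}: a homeomorphism of dynamical dimension less than $m/2$ embeds in the two-sided shift over $[0,1]^m$, and a generic observable gives an embedding. One-sided representations of finite-dimensional systems were studied by Kato \cite{Kato}.

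For actions of other groups, the sharp theorem for cubes is known under additional hypotheses. These are finite dimensionality of the space \cite{GLM}, the marker property for $\Z^k$ \cite{GQT}, or, for amenable groups, freeness together with the uniform Rokhlin property and comparison \cite{Nar24,GL}.

The factor $1/2$ in these theorems cannot be improved for cubes. Classical topology suggests, however, that cubes are not the most economical alphabets. A $d$-dimensional compactum may need a cube of dimension $2d+1$, but it always embeds in a product of $d+1$ dendrites (Nagata \cite{Nag}, Bowers \cite{Bow}; see also Sternfeld \cite{Ste}).

Guided by this fact, we show that an injective map of dynamical dimension $d<n$ has a one-sided conjugate representation over a product of $n$ dendrites (Theorem~\ref{th_main}). It follows that the least dimension of an alphabet lies between $\lceil d\rceil$ and $\lfloor d\rfloor+1$, and both bounds are attained (Section~\ref{sec_least}). This halves the bound $\lfloor 2d\rfloor+1$ of \cite{Shi}, and is an improvement even for minimal homeomorphisms. We then turn to groups of locally subexponential growth. We prove that all their actions on compact metric spaces have comparison (Theorem~\ref{th_comp}), and deduce the same bounds for them (Corollary~\ref{cor_group}). Finally, we extend Shi's theorem on cubes from $\Z$ to all these groups (Theorem~\ref{th_cube}). To our knowledge the last two results are new already for $\Z^2$. No freeness, minimality or marker hypothesis is needed.

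\section{Definitions, Notation and Basic Lemmas}

Throughout, $(X,d)$ is a non-empty compact metric space and $I=[0,1]$. A {\em system} $(X,\Gamma)$ is of one of two kinds. Either $\Gamma=\Z_+$ acts by the iterates of a continuous map $f$, in which case $gx=f^g(x)$ and we also write $(X,f)$; or $\Gamma=G$ is a countable amenable group acting by homeomorphisms. The system is {\em injective} if every $g\in\Gamma$ acts injectively. We put $F_L=\{0,\dots,L-1\}$ in the first case, and let $(F_L)$ be a left F\o lner sequence in the second. The set $\MM$ of invariant Borel probability measures is non-empty and weak$^*$ compact.

An {\em alphabet} is a compact metric space $A$. The shift on $A^\Gamma$ is given by $(ga)_u=a_{ug}$, and a {\em subshift} is a closed invariant subset. We give $C(X,A)$ the uniform metric. The {\em coding} defined by $h\in C(X,A)$ is
$$
\hat h: X\to A^\Gamma,\qquad \hat h(x)=(h(gx))_{g\in\Gamma}.
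$$
Every continuous equivariant map $X\to A^\Gamma$ has this form. If $\hat h$ is injective, it is a conjugacy onto a subshift, which as in \cite{Fu} is called a {\em conjugate representation} over $A$.

\begin{defn}
The {\rm alphabet dimension} $\adim(X,\Gamma)$ is the least covering dimension of an alphabet over which $(X,\Gamma)$ has a conjugate representation.

For a finite open cover $\MV$ of $X$ put $\ord(\MV,x)=\#\{V\in\MV: x\in V\}-1$. The {\rm dynamical dimension} {\rm \cite{Mey}} is
$$
\ddim(X,\Gamma)=\sup_{\ep>0}\ \inf_{{\rm mesh}\,\MV<\ep}\ \sup_{\mu\in\MM}\int\ord(\MV,x)\,d\mu(x).
$$
\end{defn}

The definition in \cite{Mey} is made for groups; we use the same formula for maps. For a homeomorphism, the $\Z_+$-action and the $\Z$-action have the same dynamical dimension.

A dendrite is a locally connected metric continuum with no simple closed curve. Let $D$ be Wa\.zewski's universal dendrite. It is one-dimensional, it embeds in the plane, and any two of its points are joined by a unique arc. We use two further standard facts (see \cite[Chapter X]{Nad}).
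\begin{itemize}
\item[(D1)] The identity of $D$ is a uniform limit of retractions onto non-degenerate finite trees $T\subseteq D$.
\item[(D2)] For such a tree $T$, a dense set of points $t\in T$ are end points of arcs that meet $T$ only in $t$.
\end{itemize}
Fact (D2) holds because the points $t$ for which $D\setminus\{t\}$ has infinitely many components are dense in every arc, and only finitely many of these components meet $T$.

The first two lemmas are standard compactness arguments.

\begin{lem}\label{lem_av}
{\rm (1)} Let $w_j$ be uniformly bounded upper semicontinuous functions decreasing to $w$. If $\int w\,d\mu<b$ for all $\mu\in\MM$, then the same holds for some $w_j$. In particular, a closed set of measure less than $b$ for all $\mu\in\MM$ has a closed neighborhood with the same property.

{\rm (2)} If $w$ is bounded and upper semicontinuous and $\int w\,d\mu<b$ for all $\mu\in\MM$, then for all large $L$ and all $x\in X$ we have $\sum_{g\in F_L}w(gx)<b|F_L|$.
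\end{lem}
\proof
(1) The sets $\{\mu:\int w_j\,d\mu<b\}$ form an increasing open cover of $\MM$.

(2) Otherwise there are measures $|F_L|^{-1}\sum_{g\in F_L}\delta_{gx_L}$, with $L\to\infty$, for which the integral of $w$ is at least $b$. A limit point $\mu$ lies in $\MM$, and $\int w\,d\mu\ge b$ by semicontinuity.
\qed

A {\em test pair} $(Z,W)$ consists of a closed set $Z$ and an open set $W\supseteq Z$. We put
$$
B_{Z,W}(h)=\{x\in Z:\ \hat h(x)=\hat h(y)\mbox{ for some }y\notin W\}.
$$

\begin{lem}\label{lem_baire}
{\rm (1)} Let $R\subseteq X\times X$ be closed and $\Gamma_0\subseteq\Gamma$. The set
$$
B(h)=\{x:\ \exists\, y\mbox{ with }(x,y)\in R\mbox{ and }h(gx)=h(gy)\ \forall g\in\Gamma_0\}
$$
is closed, and each neighborhood of it contains $B(h')$ for all $h'$ close enough to $h$. This applies in particular to $B_{Z,W}(h)$.

{\rm (2)} If for every test pair the maps $h$ with $B_{Z,W}(h)=\varnothing$ are dense in $C(X,A)$, then the maps with injective coding form a dense $G_\delta$ set.
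\end{lem}
\proof
(1) If $h_j\to h$, $x_j\in B(h_j)$ and $x_j\to x$, then a limit point of the corresponding $y_j$ shows that $x\in B(h)$. Both assertions follow by compactness.

(2) By (1) the condition $B_{Z,W}(h)=\varnothing$ is open. Injectivity of $\hat h$ is equivalent to this condition for countably many pairs of concentric balls, so Baire's theorem applies.
\qed

An {\em $n$-pattern} consists of $n$ finite families $\MP_1,\dots,\MP_n$ of open sets, called {\em pieces}, such that the pieces in each family are pairwise disjoint. Its {\em union} is the union of all pieces, and its {\em mesh} is their largest diameter. The next lemma is a form of the Kolmogorov--Ostrand construction \cite{Ost}, which was applied to dynamics by Levin \cite{Lev} and Meyerovitch \cite{Mey}.

\begin{lem}\label{lem_pattern}
Suppose $\theta>0$ and $\ddim(X,\Gamma)<n(1-\theta)$. Then there are $n$-patterns of arbitrarily small mesh whose union $U$ satisfies $\mu(U)>\theta$ for all $\mu\in\MM$.
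\end{lem}
\proof
Take a cover $\MV=\{V_1,\dots,V_q\}$ of small mesh with $\int\ord(\MV,x)\,d\mu<n(1-\theta)$ for all $\mu\in\MM$, and a subordinate partition of unity $p=(p_1,\dots,p_q)$. Fix an irrational $\tau\in(0,1/(nq))$, and put $E_i=\{(i+nl)\tau:l\in\Z_+\}$ for $1\le i\le n$. The components of $I\setminus E_i$ are intervals of length less than $1/q$. Let $\MP_i$ consist of the non-empty preimages under $p$ of products of $q$ such intervals. At each point some $p_j$ is at least $1/q$. This $p_j$ is positive on any piece containing the point, so each piece lies in some $V_j$.

If $x\notin U$, then each of the disjoint sets $E_i$ contains a coordinate of $p(x)$. These $n$ positive coordinates have irrational sum, so there is a further positive coordinate. Thus $\ord(\MV,x)\ge n$ off $U$, and $\mu(X\setminus U)<1-\theta$.
\qed

The advantage of $D$ over $I$ is that a piece can be sent to a side branch which no other point of $X$ visits. This is also the mechanism behind the classical results of \cite{Bow,Ste}.

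\begin{lem}\label{lem_mark}
For every non-empty open set $\MO\subseteq C(X,D^n)$ there is $\ep>0$ with the following property. Given an $n$-pattern of mesh less than $\ep$ and a compact subset $Q$ of its union, there is $h\in\MO$ such that every fibre of $h$ that meets $Q$ lies in a single piece.
\end{lem}
\proof
By (D1), $\MO$ contains a map $(v_1,\dots,v_n)$ whose coordinates take values in a finite tree $T$. Choose $\eta>0$ so that the map stays in $\MO$ when each coordinate is changed by at most $2\eta$. Cover $T$ by connected relatively open sets of diameter less than $\eta$. Choose $\ep$ so that each $v_i$ sends every set of diameter less than $\ep$ into one of them.

Let the pattern and $Q$ be given. Write $Q$ as a union of compact sets $Q_{i,P}\subseteq P$, where $P\in\MP_i$. Fix $i$. For $P\in\MP_i$ choose a member $C_P\supseteq v_i(P)$ of the cover of $T$. By (D2) there are distinct points $t_P\in C_P$ and arcs $J_P$ of diameter less than $\eta$, from $t_P$ to a point $e_P\ne t_P$, with $J_P\cap T=\{t_P\}$. These arcs are disjoint, because the only arc from $t_P$ to $t_{P'}$ lies in $T$. Give the finite tree $T\cup\bigcup_PJ_P$ a path metric.

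Let $\chi_P:X\to I$ be continuous, equal to $1$ on $Q_{i,P}$, with support in $P$. For $x\in P$, let $h_i(x)$ be the point reached by travelling the fraction $\chi_P(x)$ of the arc from $v_i(x)$ to $e_P$. Outside the pieces of $\MP_i$ put $h_i=v_i$. Then $h_i$ is continuous and $h_i(P)\subseteq C_P\cup J_P$. Hence $h=(h_1,\dots,h_n)\in\MO$, and $Q_{i,P}\subseteq h_i^{-1}(e_P)\subseteq P$.
\qed

The last lemma is a counterpart, for $D^n$, of the almost embedding theorem \cite[Theorem 10.1]{Mey}.

\begin{lem}\label{lem_null}
Let $(X,\Gamma)$ be injective with $\ddim(X,\Gamma)<n$. For a dense set of $h\in C(X,D^n)$ we have $\mu(B_{Z,W}(h))=0$ for all test pairs and all $\mu\in\MM$.
\end{lem}
\proof
Fix $\theta$ as in Lemma~\ref{lem_pattern}. Let $Y_j(h)$ be the set of $x$ such that $h(x)=h(y)$ for some $y$ with $d(x,y)\ge1/j$. Let ${\cal H}_j$ be the set of $h$ with $\mu(Y_j(h))<1-\theta$ for all $\mu\in\MM$. It is open by Lemmas~\ref{lem_av}(1) and \ref{lem_baire}(1).

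To see that it is dense, let $\MO$ and $\ep$ be as in Lemma~\ref{lem_mark}. Take a pattern from Lemma~\ref{lem_pattern} of mesh less than $\min(\ep,1/j)$. By Lemma~\ref{lem_av}(1), its union contains a compact $Q$ with $\mu(X\setminus Q)<1-\theta$ for all $\mu\in\MM$. Lemma~\ref{lem_mark} gives $h\in\MO$ with $Y_j(h)\cap Q=\varnothing$, and so $h\in{\cal H}_j$.

Let $h$ belong to the dense set $\bigcap_j{\cal H}_j$. The increasing union $Y=\bigcup_jY_j(h)$ has $\mu(Y)\le1-\theta$ for all $\mu\in\MM$. The set $Y_\infty=\bigcap_{g}g^{-1}Y$ satisfies $Y_\infty\subseteq g^{-1}Y_\infty$ for all $g$, so it is invariant up to $\mu$-null sets. If $\mu(Y_\infty)>0$, the normalized restriction of $\mu$ to $Y_\infty$ would be an invariant measure giving $Y$ mass one. So $\mu(Y_\infty)=0$. Finally, if $x\ne y$ and $\hat h(x)=\hat h(y)$, then $gx\ne gy$ for all $g$, and hence $x\in Y_\infty$.
\qed

\section{Conjugate Representations over Dendrites}

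Lemma~\ref{lem_null} leaves a null set of points that the coding may confuse with others. We remove it by recording, at a later time, that an orbit has passed near this set.

\begin{thm}\label{th_main}
Let $f:X\to X$ be continuous and injective, with $\ddim(X,f)<n$. Then for a dense $G_\delta$ set of $h\in C(X,D^n)$ the map
$$
x\mapsto(h(x),h(f(x)),h(f^2(x)),\cdots)
$$
is injective. In particular $(X,f)$ has a conjugate representation over the $n$-dimensional alphabet $D^n$.
\end{thm}
\proof
Fix a test pair $(Z,W)$ and a non-empty open set $\MO\subseteq C(X,D^n)$. By Lemma~\ref{lem_baire}(2) it suffices to find $h\in\MO$ with $B_{Z,W}(h)=\varnothing$. Fix $\theta$ as in Lemma~\ref{lem_pattern}, and take $h_0\in\MO$ from Lemma~\ref{lem_null}. Choose closed neighborhoods $B,B'$ of $B_{Z,W}(h_0)$ with
$$
B\subseteq{\rm int}\,B',\qquad B'\subseteq W,\qquad \mu(B')<\theta/2\quad\forall\mu\in\MM.
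$$
Shrink $\MO$ around $h_0$ so that $B_{Z,W}(h)\subseteq B$ for all $h\in\MO$, and let $\ep$ be given by Lemma~\ref{lem_mark}. Take a pattern from Lemma~\ref{lem_pattern}, with mesh less than $\ep$ and union $U$. By Lemma~\ref{lem_av}(2) there is $L$ such that each orbit segment of length $L$ visits $U$ more than $\theta L$ times, and visits $B'$ fewer than $\theta L/2$ times.

We first construct continuous functions $\varphi_0,\dots,\varphi_{L-1}:X\to I$ such that
\begin{itemize}
\item[(i)] $\varphi_0=1$ on $B$, and $\supp\varphi_0\subseteq B'$;
\item[(ii)] $\varphi_{k+1}\circ f=\varphi_k$ for $0\le k<L-1$;
\item[(iii)] at each point, fewer than $\theta L/2$ of the $\varphi_k$ are non-zero.
\end{itemize}
Since $f$ is injective, the preimages of a point under $f^0,\dots,f^{L-1}$ lie on one orbit segment of length at most $L$. So each point belongs to fewer than $\theta L/2$ of the compact sets $f^k(B')$, $k<L$. The same is true of small open neighborhoods $V_k$ of these sets. Replacing $V_k$ by $\bigcap_{k\le j<L}f^{-(j-k)}(V_j)$, we may assume $f(V_k)\subseteq V_{k+1}$.

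Choose $\varphi_0$ satisfying (i). If $\varphi_k$ has support in $V_k$, then $\varphi_k\circ f^{-1}$ is continuous on $f(X)$, with support in $V_{k+1}$. By Tietze's theorem and a cut-off it extends to $\varphi_{k+1}:X\to I$, with support in $V_{k+1}$. This gives (ii) and (iii).

Now choose distinct numbers $t_0,\dots,t_{L-1}\in(0,1)$. Remove from each piece the points where $\varphi_k=t_k$ for some $k$, and divide what remains according to the signs of the $L$ functions $\varphi_k-t_k$. We get a new $n$-pattern of mesh less than $\ep$, with union
$$
U^*=\{z\in U:\ \varphi_k(z)\ne t_k\mbox{ for all }k<L\}.
$$

We claim that every $x\in X$ has $f^u(x)\in U^*$ for some $0\le u<L$. For $0\le j<L$ put $v_j=\varphi_0(f^j(x))$ and $v_{-j}=\varphi_j(x)$. By (i) and (iii), fewer than $\theta L$ of these numbers are non-zero. By (ii),
$$
\varphi_k(f^u(x))=v_{u-k},\qquad 0\le k,u<L.
$$
A given $v_j$ equals $t_k$ for at most one $k$. In that case it is non-zero, and it rules out only the time $u=j+k$. So fewer than $\theta L$ times are ruled out, whereas $f^u(x)\in U$ for more than $\theta L$ times. This proves the claim.

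By compactness the claim remains true with some compact $Q\subseteq U^*$ in place of $U^*$. Apply Lemma~\ref{lem_mark} to $Q$ and the new pattern, to get $h\in\MO$. Suppose $x\in B$ and $\hat h(x)=\hat h(y)$, and take $u<L$ with $f^u(x)\in Q$. Then $f^u(x)$ and $f^u(y)$ lie in the same new piece. Since $\varphi_u(f^u(x))=\varphi_0(x)=1>t_u$, we get
$$
\varphi_0(y)=\varphi_u(f^u(y))>t_u>0,
$$
and so $y\in B'\subseteq W$. Thus $B_{Z,W}(h)$ misses $B$. It is also contained in $B$, so it is empty.
\qed

\begin{cor}\label{cor_main}
Let $f:X\to X$ be continuous, with $\ddim(X,f)<n$.

{\rm (1)} If $f$ is injective, it has a one-sided conjugate representation over $I^{2n}$.

{\rm (2)} In general, the natural extension of $f$ has a one-sided conjugate representation over $D^n$.
\end{cor}
\proof
(1) holds because $D$ embeds in $I^2$. The natural extension is the homeomorphism $\tilde f$ that applies $f$ to each coordinate of $\tilde X=\{(x_j)_{j\le0}:f(x_{j-1})=x_j\}$. Each coordinate map $\tilde X\to X$ carries invariant measures to invariant measures. Fine covers of $X$, pulled back by remote coordinates, give arbitrarily fine covers of $\tilde X$. So $\ddim(\tilde X,\tilde f)\le\ddim(X,f)$, and (2) follows.
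\qed

\begin{rem}\label{rem_inj}
Injectivity cannot be dropped from Theorem~\ref{th_main}. A constant map has dynamical dimension zero, since its only invariant measure is a point mass. But its coding $\hat h$ is injective only if $h$ is. For such a map the alphabet $X$ of {\rm \cite{Fu}} cannot be improved.
\end{rem}

\section{The Least Dimension of an Alphabet}\label{sec_least}

One may ask whether another alphabet could do better than $D^n$. The following bound was proved for cubes in \cite[Theorem 8.1]{Mey}.

\begin{thm}\label{th_lower}
If $(X,\Gamma)$ has a conjugate representation over $A$, then $\ddim(X,\Gamma)\le\dim A$.
\end{thm}
\proof
Let $\dim A=n<\infty$, let $\hat h$ be injective, and let $\ep>0$. By compactness there are a finite $F\subseteq\Gamma$ and $\eta>0$ such that, whenever $d(x,y)\ge\ep$, the points $h(gx)$ and $h(gy)$ are at least $\eta$ apart for some $g\in F$. Choose finitely many pairs of disjoint closed subsets of $A$, such that any two points at least $\eta$ apart lie in opposite members of some pair. Take one copy $(E_{g,l},E'_{g,l})_l$ of this list for each $g\in F$.

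By the theorem on partitions \cite[Theorem 1.7.9]{Eng}, any $n+1$ pairs of disjoint closed sets in $A$ have partitions with empty intersection. So the pairs can be enlarged, remaining closed and disjoint, until their gaps $A\setminus(E\cup E')$ have no common point. Do this in turn for each choice of $n+1$ of our pairs. Urysohn's lemma then gives $\xi_{g,l}:A\to I$, equal to $0$ on $E_{g,l}$ and to $1$ on $E'_{g,l}$, such that at each point at most $n$ of these functions have values in $(0,1)$.

The map $\Psi(x)=(\xi_{g,l}(h(gx)))_{g,l}$ into a cube separates any two points at distance at least $\ep$. Triangulate the cube finely, and let $\MV$ be the pull-back of the cover by open stars of vertices. Then $\MV$ has mesh at most $\ep$, and $\ord(\MV,x)$ is at most the number of coordinates of $\Psi(x)$ in $(0,1)$. For $\mu\in\MM$, invariance gives
$$
\int\ord(\MV,x)\,d\mu\le\sum_{g,l}\mu\{x:0<\xi_{g,l}(h(x))<1\}\le n.
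$$
As $\ep$ is arbitrary, the theorem follows.
\qed

Theorems~\ref{th_main} and \ref{th_lower} together answer the question of the Introduction.

\begin{thm}\label{th_formula}
Let $f:X\to X$ be continuous and injective. Then $\adim(X,f)$ is finite if and only if $\ddim(X,f)$ is finite, and in that case
$$
\lceil\ddim(X,f)\rceil\le\adim(X,f)\le\lfloor\ddim(X,f)\rfloor+1.
$$
The two bounds coincide unless $\ddim(X,f)$ is an integer. \hfill$\Box$
\end{thm}

For the identity of $I^n$ both dimensions are $n$. The other value also occurs, for every integer $n\ge0$.

\begin{eg}
A homeomorphism with $\ddim=n$ and $\adim=n+1$.
\end{eg}

Let $A_0$ be the disjoint union of $I^n$ and $I^{n+1}$, with the maximum norm on each cube and distance $1$ between the cubes. Let $X\subseteq A_0^{\Z}$ consist of the sequences with at most one entry in $I^{n+1}$, and let $\sigma$ be the shift. Every invariant measure is carried by $Y=(I^n)^{\Z}$. A fine open cover of $Y$ extends to a fine open cover of $X$ with the same order on $Y$. So $\ddim(X,\sigma)\le n$, by Theorem~\ref{th_lower} for the $\Z$-action on $Y$. The point masses on the fixed point set, a copy of $I^n$, give equality.

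Suppose that $\dim A\le n$ and that $h:X\to A$ has an injective coding, even a two-sided one. There are $R$ and $\eta>0$ such that $x_0,y_0$ are at distance less than $1$ whenever $h(\sigma^ix),h(\sigma^iy)$ are at distance less than $\eta$ for all $|i|\le R$. Choose $L$ so that sequences agreeing on $[-L,L]$ have $h$-values at distance less than $\eta/2$. Put $M=2(L+R)+1$.

Regard $w\in I^{n+1}\times(I^n)^{M-1}=I^{nM+1}$ as a sequence of period $M$. Let $w^{(j)}\in X$ agree with $\sigma^jw$ on $[-L-R,L+R]$ and equal $0\in I^n$ elsewhere. Define
$$
H:I^{nM+1}\to A^M,\qquad H(w)=(h(w^{(j)}))_{j\in\Z/M\Z}.
$$
For $|i|\le R$, the sequences $\sigma^iw^{(j)}$ and $w^{(i+j)}$ agree on $[-L,L]$. Hence $H(w)=H(w')$ implies $\|w_j-w_j'\|<1$ for all $j$, and no fibre of $H$ meets two opposite faces of the cube. Since $\dim A^M\le nM$, pulling back a fine cover of $A^M$ contradicts Lebesgue's covering theorem. So $\adim(X,\sigma)=n+1$.

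\begin{eg}
Minimal systems for which cubes need twice the dimension.
\end{eg}

By \cite{LT}, for each $n\ge1$ there is a minimal homeomorphism of mean dimension $n-\frac12$ that does not embed in $(I^{2n-1})^{\Z}$. For infinite minimal homeomorphisms, mean dimension equals dynamical dimension \cite[Section 9]{Mey}. So this system has alphabet dimension exactly $n$, while the smallest cube that can serve is $I^{2n}$.

\section{Comparison}

The count in Theorem~\ref{th_main} used the fact that $F_L-F_L$ has at most $2|F_L|$ elements. For more general groups we replace it by the following property, introduced by Kerr \cite{Kerr}.

\begin{defn}
An action of $G$ on $X$ has {\rm comparison} if, whenever $B$ is closed, $U$ is open and $\mu(B)<\mu(U)$ for all $\mu\in\MM$, there are open sets $O_1,\dots,O_N$ covering $B$ and elements $k_1,\dots,k_N\in G$ such that the sets $k_iO_i$ are pairwise disjoint subsets of $U$.

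A countable group has {\rm locally subexponential growth} if $|K^j|^{1/j}\to1$ for every non-empty finite subset $K$.
\end{defn}

Such groups are amenable. They include the countable abelian, nilpotent and locally finite groups, and the groups of intermediate growth.

On zero-dimensional spaces, comparison was proved for these groups by Downarowicz and Zhang \cite{DZ}, and for all countably infinite amenable groups by Glasner and Liu \cite{GlL}. On arbitrary compact metric spaces, Naryshkin \cite{Nar22} proved it for minimal actions of groups of polynomial growth. The next theorem has no hypothesis on the space or on the action.

\begin{thm}\label{th_comp}
Every action of a group $G$ of locally subexponential growth on a compact metric space has comparison.
\end{thm}

In the proof, points of $B$ bid for nearby points of $U$ on their orbits and raise their bids until they receive enough, in the spirit of auction algorithms \cite{Ber}. Playing expansion against growth is the idea of \cite{DZ}. To pass from fractional shares to disjoint open sets, we take the bids to be staggered staircases, a device that goes back to Kolmogorov (see \cite{Ost}).

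\medskip
\proof
Let $B$ and $U$ be as in the definition.

{\em Step 1: expansion.} Apply Lemma~\ref{lem_av} to $(1+3/j)1_{B_j}-1_{U_j}$, where $B_j$ is the closed $1/j$-neighborhood of $B$ and $U_j=\{x:d(x,X\setminus U)>1/j\}$. We get $\gamma>0$, a closed neighborhood $B'$ of $B$, an open set $U'$ with $\overline{U'}\subseteq U$, and a non-empty finite $F\subseteq G$ such that
$$
\#\{g\in F:gx\in U'\}\ge(1+3\gamma)\,\#\{g\in F:gx\in B'\},\qquad\forall x\in X.
$$
Let $K=FF^{-1}=K^{-1}$, with distinct elements $k_1,\dots,k_N$. If $S\subseteq G$ is finite and $Sx\subseteq B'$, then
\begin{equation}\label{hall}
\#\{u\in KS:ux\in U'\}\ge(1+3\gamma)|S|.
\end{equation}
Indeed, sum the previous inequality over the points $gx$ with $g\in F^{-1}S$. The corresponding sets $Fg$ have union $KS$. They cover each element of $S$ exactly $|F|$ times, and each element of $G$ at most $|F|$ times.

Choose continuous $\chi,\omega:X\to I$ with $\chi=1$ on $B$, $\chi=0$ off $B'$, $\omega=1$ on $U'$ and $\omega=0$ off $U$.

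\smallskip
{\em Step 2: bids and shares.} Fix $\lambda>\max(4,2N/\gamma)$. For $1\le i\le N$ define $a_i:[0,\infty)\to[0,\infty)$ by $a_i(0)=0$ and linear interpolation between the values
$$
a_i(\lambda^j)=\lambda^j,\qquad a_i(\lambda^{j+N}/2)=2\lambda^j\qquad(j\in\Z,\ j\equiv i\bmod N).
$$
Then $a_i$ is continuous, and its slopes lie in $[c,2]$, where $c=(\lambda^N/2-1)^{-1}$. In particular $ct\le a_i(t)\le2t$. The sets $E_i=\bigcup_{j\equiv i}[\lambda^j/2,\lambda^j]$ are pairwise disjoint, and
\begin{equation}\label{stair}
t>0,\ t\notin E_i\ \Longrightarrow\ a_i(t)\in[\lambda^j,2\lambda^j]\mbox{ for some }j\equiv i\bmod N.
\end{equation}
For a continuous function $s:X\to[0,\infty)$ put
\begin{equation}\label{share}
\pi_i(z)=\frac{a_i(s(k_i^{-1}z))}{1+\sum_{l=1}^Na_l(s(k_l^{-1}z))},\qquad
\Phi_s(x)=\sum_{i=1}^N\omega(k_ix)\,\pi_i(k_ix).
\end{equation}
Thus $x$ bids $a_i(s(x))$ for the point $k_ix$, and $\Phi_s(x)$ is the total that $x$ receives.

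It is enough to find $s$ with $\Phi_s>1+\gamma$ on $B$. To see this, put
$$
O_i=\{x:\ k_ix\in U,\ \ \pi_i(k_ix)>2/\lambda,\ \ s(x)\notin E_i\}.
$$
The middle condition forces $s(x)>0$, and $E_i\cup\{0\}$ is closed, so $O_i$ is open. If $x$ lies in no $O_i$, then all terms of $\Phi_s(x)$ but at most one are at most $2/\lambda$. Hence $\Phi_s(x)\le1+2N/\lambda<1+\gamma$, and so the $O_i$ cover $B$. Suppose $z\in k_iO_i\cap k_lO_l$ with $i\ne l$. By (\ref{stair}), one of $\pi_i(z),\pi_l(z)$ is at most $2/\lambda$ times the other, and thus at most $2/\lambda$. This is a contradiction, so the sets $k_iO_i\subseteq U$ are disjoint.

\smallskip
{\em Step 3: an a priori bound.} We show that there is $\Lambda$ such that $s\le\Lambda$ whenever $s$ vanishes off $B'$ and $\Phi_s\le1+2\gamma$ on $X$. Choose $\tau\in(0,1)$ so small that
$$
r=\Big(1-\frac{(2N+1)\tau}{c}\Big)\frac{1+3\gamma}{1+2\gamma}>1.
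$$
Choose $R$ with $|K^{2R}|<r^R$, and put $\Lambda=\tau^{-R}$. Suppose $s(x)>\Lambda$, and let
$$
S_j=\{g\in K^{2j}:\ s(gx)\ge\tau^js(x)\},\qquad0\le j\le R.
$$
Then $|S_0|=1$ and $S_jx\subseteq B'$. Let $j<R$ and $u\in KS_j$. The denominator in (\ref{share}) at $z=ux$ is at least $c\tau^js(x)$. All the elements $k_l^{-1}u$ lie in $K^{2j+2}$. So the terms of the denominator with $k_l^{-1}u\notin S_{j+1}$, together with the term $1$, add up to at most $(2N+1)\tau^{j+1}s(x)$. Therefore
$$
\sum_{l:\ k_l^{-1}u\in S_{j+1}}\pi_l(ux)\ge1-\frac{(2N+1)\tau}{c}.
$$
Summing over the $u\in KS_j$ with $ux\in U'$, and using (\ref{hall}), we get
$$
(1+2\gamma)|S_{j+1}|\ge\sum_{g\in S_{j+1}}\Phi_s(gx)\ge\Big(1-\frac{(2N+1)\tau}{c}\Big)(1+3\gamma)|S_j|.
$$
Hence $|S_R|\ge r^R>|K^{2R}|$, a contradiction.

\smallskip
{\em Step 4: raising the bids.} Define continuous functions on $X$ by
$$
s_0=0,\qquad e_t=(1+2\gamma)\chi-\Phi_{s_t},\qquad s_{t+1}=s_t+\frac{e_t}{2N}.
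$$
Fix $x$, and view functions on $X$ as functions on $G$ through $g\mapsto gx$. Formula (\ref{share}) then makes sense for every $s:G\to[0,\infty)$, and $\Phi_s(g)$ depends only on the values of $s$ on $K^2g$. Raising a single value $s(g)$ by $v\ge0$ has the following effects.
\begin{itemize}
\item[(a)] $\Phi_s(g)$ increases by at most $2Nv$.
\item[(b)] No other value of $\Phi_s$ increases.
\item[(c)] If $gx\in B'$ and $s$ stays bounded by $\Lambda$, the sum of all the changes in $\Phi_s$ is at least $cv/(1+2N\Lambda)^2$.
\end{itemize}
Here (a) and (b) are read off from (\ref{share}). The sum in (c) equals $\sum_i\omega(k_ig)(1/b_i-1/b_i')$, where $b_i$ and $b_i'$ are the denominators at $k_ig$ before and after the change. We have $b_i+cv\le b_i'\le1+2N\Lambda$, and $\omega(k_ig)=1$ for some $i$ by (\ref{hall}). This gives (c).

By (a), (b) and induction on $t$, we have $0\le e_t\le(1+2\gamma)\chi$. So the $s_t$ are non-negative and vanish off $B'$, and $s_t\le\Lambda$ by Step 3.

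Let $S\subseteq G$ be finite and $S'=K^2S$. Let $\tilde s$ equal $s_{t+1}$ on $S'$ and $s_t$ elsewhere, and put $\tilde e=(1+2\gamma)\chi-\Phi_{\tilde s}$. Then $\tilde e=e_{t+1}$ on $S$. By (a) and (b), $\tilde e\ge0$ on $S'$ and $\tilde e\ge e_t$ off $S'$. Applying (c) to the elements of $S'$ one at a time gives
$$
\sum_{g\in G}(\tilde e(g)-e_t(g))\le-c'\sum_{g\in S'}e_t(g),\qquad c'=\frac{c}{2N(1+2N\Lambda)^2},
$$
where the sum on the left has finitely many non-zero terms. It follows that
$$
\sum_{g\in S}e_{t+1}(g)\le\sum_{g\in S'}\tilde e(g)\le(1-c')\sum_{g\in K^2S}e_t(g).
$$
Iterating, with $S$ initially the identity alone, we obtain
$$
e_t(x)\le(1+2\gamma)(1-c')^t\,|K^{2t}|.
$$
The right side does not depend on $x$ and tends to zero. So $\Phi_{s_t}>1+\gamma$ on $B$ for large $t$, and Step 2 completes the proof.
\qed

\section{Representations for Group Actions}

We now carry the results over to groups, beginning with the alphabets $D^n$.

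\begin{thm}\label{th_group}
Let a countable amenable group $G$ act on $X$ with comparison, and suppose $\ddim(X,G)<n$. Then $\hat h$ is injective for a dense $G_\delta$ set of $h\in C(X,D^n)$.
\end{thm}
\proof
Fix a test pair $(Z,W)$, a non-empty open set $\MO$, and $\theta$ as in Lemma~\ref{lem_pattern}. As in Theorem~\ref{th_main}, after shrinking $\MO$ we have a closed set $B\subseteq W$ such that $\mu(B)<\theta$ for all $\mu\in\MM$ and $B_{Z,W}(h)\subseteq B$ for all $h\in\MO$. Let $\ep$ be given by Lemma~\ref{lem_mark}. Take a pattern from Lemma~\ref{lem_pattern}, with mesh less than $\ep$ and union $U$.

By comparison there are open sets $O_j$ covering $B$, with disjoint translates $k_jO_j\subseteq U$. We may assume $O_j\subseteq W$. Choose compact sets $Q_j\subseteq O_j$ that still cover $B$. Replace each piece $P$ by the sets $P\cap k_jO_j$, and apply Lemma~\ref{lem_mark} with $Q=\bigcup_jk_jQ_j$ to get $h\in\MO$. If $x\in Q_j$ and $\hat h(x)=\hat h(y)$, then $k_jx$ and $k_jy$ lie in the same new piece, so $y\in O_j\subseteq W$. Hence $B_{Z,W}(h)=\varnothing$, and Lemma~\ref{lem_baire}(2) applies.
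\qed

Combining this with Theorems~\ref{th_lower} and \ref{th_comp}, we obtain:

\begin{cor}\label{cor_group}
For every action of a group $G$ of locally subexponential growth, $\adim(X,G)$ is finite if and only if $\ddim(X,G)$ is finite, and then
$$
\lceil\ddim(X,G)\rceil\le\adim(X,G)\le\lfloor\ddim(X,G)\rfloor+1.
$$
\end{cor}

Since $D^n$ embeds in $I^{2n}$, Theorem~\ref{th_group} also gives a representation over $I^m$ when $m$ is even and $\ddim(X,G)<m/2$. For odd $m$, and for genericity, we argue differently. Like Shi \cite{Shi}, we perturb by a sum of functions of translates of a partition of unity. These functions will be polynomials, as in \cite{SYC} and \cite{GL}, and the next lemma is a general position statement of the kind used there. The new step is a rank estimate, which turns a failure of injectivity into exponential growth of $G$.

Let $\Delta\subseteq\R^q$ be the standard simplex. For $z\in\Delta$ let $\kappa(z)$ be the dimension of the open face containing $z$.

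\begin{lem}\label{lem_gp}
Let $K$ be a finite set, and let $\Pi$ be the space of polynomial maps $\R^q\to\R^m$ of degree at most $r_0$. Almost every $(\psi_k)\in\Pi^K$ has the following property. If $V\subseteq\Delta$ has at most $r_0$ points, and an integer matrix $M$ of rank $\rho$, with columns indexed by $K\times V$, satisfies
$$
\sum_{k\in K,\ z\in V}M_{u,(k,z)}\,\psi_k(z)=0\qquad\mbox{for every row }u,
$$
then $m\rho\le\sum_{z\in V}\kappa(z)$.
\end{lem}
\proof
Number the points of $V$, and keep only $\rho$ independent rows. There are countably many choices for the matrix and for the list of open faces containing the points; fix one. Let $\Omega$ be the manifold of tuples of distinct points in these faces, so that $\dim\Omega=\sum\kappa(z)$. The left sides of the equations define a smooth map $\Pi^K\times\Omega\to\R^{m\rho}$. By polynomial interpolation it is linear and onto in the first variable, so it is a submersion. Its zero set is thus a manifold of dimension $\dim\Pi^K+\dim\Omega-m\rho$. If $m\rho>\dim\Omega$, the projection of this manifold to $\Pi^K$ has measure zero.
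\qed

\begin{thm}\label{th_cube}
Let a group $G$ of locally subexponential growth act on $X$, with $\ddim(X,G)<m/2$. Then $\hat h:X\to(I^m)^G$ is injective for a dense $G_\delta$ set of $h\in C(X,I^m)$.
\end{thm}
\proof
Fix a test pair $(Z,W)$, a non-empty open set $\MO$, and $h_0\in\MO$ with values in $(0,1)^m$. Choose $b$ and $\delta>0$ with $2\ddim(X,G)<b<b+2\delta<m$. Take a cover $\MV=\{V_1,\dots,V_q\}$ with $\int\ord(\MV,x)\,d\mu<b/2$ for all $\mu\in\MM$, points $x_j\in V_j$, and a partition of unity $p:X\to\Delta$ with $\supp p_j\subseteq V_j$. Put $\ell(z)=\sum_jz_jh_0(x_j)$. If $\MV$ is fine enough, then $\ell\circ p\in\MO$, and $p(x)\ne p(y)$ whenever $x\in Z$ and $y\notin W$.

The upper semicontinuous function $\sum_j1_{\supp p_j}-1$ lies between $\kappa\circ p$ and $\ord(\MV,\cdot)$. By Lemma~\ref{lem_av}(2) there is a finite $K\subseteq G$ with
\begin{equation}\label{window}
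\sum_{k\in K}\kappa(p(kx))<\frac b2|K|,\qquad\forall x\in X.
\end{equation}
After a right translation we may assume that $K$ contains the identity $1_G$. Put $r=m/(b+2\delta)>1$ and $S_j=(KK^{-1})^j$, and choose $R$ with
\begin{equation}\label{growth}
(q+\delta)|S_R|<\delta r^R.
\end{equation}
Take $(\psi_k)$ as in Lemma~\ref{lem_gp}, with $r_0=2|S_R|$. We may choose $\psi_{1_G}$ so close to $\ell$, and the other $\psi_k$ so small, that
$$
h(x)=\sum_{k\in K}\psi_k(p(kx))
$$
defines an element of $\MO$. We show that $\hat h(x)=\hat h(y)$ implies $p(x)=p(y)$. Then $B_{Z,W}(h)=\varnothing$, and Lemma~\ref{lem_baire}(2) applies.

Suppose that $\hat h(x)=\hat h(y)$ and $p(x)\ne p(y)$. For $g\in G$, $z\in\Delta$ and finite $S\subseteq G$ put
\begin{gather*}
c(g,z)=1_{\{z\}}(p(gx))-1_{\{z\}}(p(gy)),\\
V(S)=\{z:c(g,z)\ne0\mbox{ for some }g\in S\},\qquad \nu(S)=\sum_{z\in V(S)}(\kappa(z)+\delta).
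\end{gather*}
Then $|V(S)|\le2|S|$, $\nu(S)\le2(q+\delta)|S|$ and $\nu(S_0)\ge2\delta$.

Fix $j<R$. Consider the matrix with rows $u\in K^{-1}S_j$, columns $(k,z)\in K\times V(S_{j+1})$ and entries $c(ku,z)$, and let $\rho$ be its rank. For each row,
$$
\sum_{k,z}c(ku,z)\psi_k(z)=h(ux)-h(uy)=0.
$$
So Lemma~\ref{lem_gp} gives $m\rho\le\nu(S_{j+1})$.

To bound $\rho$ from below, give the column $(k,z)$ the weight $\kappa(z)+\delta$, and choose $\rho$ rows that span the row space. By (\ref{window}), applied to $ux$ and $uy$, the columns in which a given row $u$ is non-zero have total weight at most $(b+2\delta)|K|$. On the other hand, let $k\in K$ and $z\in V(S_j)$, say $c(g,z)\ne0$ with $g\in S_j$. The column $(k,z)$ is non-zero in the row $k^{-1}g$, and hence in one of the chosen rows. These columns have total weight $|K|\nu(S_j)$. Therefore
$$
|K|\,\nu(S_j)\le\rho\,(b+2\delta)|K|.
$$
The two estimates give $\nu(S_{j+1})\ge r\,\nu(S_j)$. So $2\delta r^R\le\nu(S_R)\le2(q+\delta)|S_R|$, which contradicts (\ref{growth}).
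\qed

\begin{rem}
For $G=\Z$, Theorem~\ref{th_cube} is the main theorem of {\rm \cite{Shi}}. For no group can its hypothesis be weakened to $\ddim(X,G)\le m/2$: consider the trivial action on an $n$-dimensional compactum that does not embed in $\R^{2n}$.
\end{rem}

\section{Final Remarks}

For an injective map of finite dynamical dimension $d$ on a compact metric space $X$, a conjugate representation is now available over each of the following alphabets:
\begin{itemize}
\item[(A)] the space $X$ itself, which may be infinite-dimensional \cite{Fu};
\item[(B)] a cube of dimension $\lfloor2d\rfloor+1$, if the map is a homeomorphism and two-sided sequences are allowed \cite{Shi};
\item[(C)] a product of $\lfloor d\rfloor+1$ dendrites, with one-sided sequences.
\end{itemize}
By Section~\ref{sec_least}, no bound depending only on $d$ can improve (C).

Three questions are not settled here. When $d$ is an integer, we have no criterion that decides between the alphabet dimensions $d$ and $d+1$. For non-injective maps, Remark~\ref{rem_inj} shows that an invariant which also sees the fibres of the map is needed. Finally, the growth condition is used in the proofs of both Theorem~\ref{th_comp} and Theorem~\ref{th_cube}, and we do not know whether these theorems hold for all amenable groups. By Theorem~\ref{th_group}, any extension of Theorem~\ref{th_comp} to further amenable groups would extend Corollary~\ref{cor_group} to them as well.

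\end{document}
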